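# Marginals of self-concordant measures and Gaussian approximation of posteriors in any dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let a measure on $\mathbb R^p$ have a density proportional to $e^{-nh}$, where $h$ is a standard self-concordant function. We prove that for $n\ge1$ every marginal has the same form with the same $n$, and that this fails for every $n<1$. This third order counterpart of Prékopa's theorem removes the parameter dimension from the Gaussian approximation of self-concordant posteriors, even when $p\gg n$ and the posterior does not concentrate near its mode. Every linear functional is within total variation distance $(n-8)^{-1/2}$ of a Gaussian law, and the Gamma law is exactly extremal. Simultaneous credible bands for $m$ functionals are Gaussian if $\log^5 m\ll n$. Credible ellipsoids are Gaussian if their own effective dimension is $o(n)$, and this condition is sharp. The results apply to Gaussian graphical models on arbitrary graphs, log-concave exponential families, and Poisson inverse problems.

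*MSC Subject Classification:* Primary 62F15. Secondary 60E15, 60F05, 52A40.

## 1 Introduction

How large can a model be before its posterior stops being Gaussian? Spokoiny (2022) bounded the total variation error of Laplace approximation by $\sqrt{\mathtt p_G^3/n}$, where $n$ is the sample size and $\mathtt p_G$ is an effective dimension. He observed that concentration of the posterior needs only $\mathtt p_G\ll n$, and raised the question of what happens between the two thresholds. The condition for Laplace approximation was later relaxed to $p^2\ll n$ by Kasprzak, Giordano and Broderick (2025) and Katsevich (2025), and to its effective dimension version by Katsevich and Spokoiny (2025). For the full posterior this cannot be improved in general. Katsevich and Katsevich (2026) reach $p^{L+1}\ll n^L$ for any fixed $L$, using non-Gaussian approximations built from higher derivatives. All these results expand the log-density around its mode, and so they stop at the concentration threshold.

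Marginals have been studied separately. Spokoiny (2023) approximates a low dimensional marginal by a Gaussian mixture if $\mathtt p_G\ll n$, and by one Gaussian law if $\mathtt p_G^2\ll n$ or under orthogonality conditions. Rosa (2026) obtains semiparametric bounds by Stein's method, with conditions imposed on posterior contraction sets. Without contraction, limit theorems are available for particular regression models; see Lee, Deb and Mukherjee (2025) and Sáenz and Sur (2026). For a general log-concave measure, the theorem of Klartag (2007) shows that most directions are nearly Gaussian, but it says nothing about a prescribed one.

### 1.1 Motivation: the marginal posterior

Let the posterior density be proportional to $e^{-V(x,y)}$, where $x$ is the target and $y$ is a nuisance parameter. Inference about $x$ uses the potential
$$
W(x)=-\log\int e^{-V(x,y)}\,dy. \tag{1.1}
$$
If $V$ is convex, so is $W$ (Prékopa, 1973). Convexity does not make a measure nearly Gaussian. For that one needs a third derivative which is small relative to the second. The affine invariant form of this requirement is the self-concordance of Nesterov and Nemirovski (1994), and the conditions of Spokoiny (2022) are a local version of it. Self-concordance is known to survive *minimization* in $y$. The question for Bayesian inference is whether it survives *integration* in $y$.

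### 1.2 Challenges

**Nuisance dimension.** Expanding (1.1) around the conditional mode produces a log-determinant and further corrections, whose bounds grow with the dimension of $y$.

**Absence of concentration.** For $p\gg n$ the Hessian at a typical posterior draw need not be comparable with the Hessian at the mode. There is then no reference point for a Taylor expansion.

**High dimensional credible sets.** Balls and simultaneous bands depend on many coordinates, so results for low dimensional marginals do not cover them.

### 1.3 This paper's contributions

**A third order Prékopa theorem.** Theorem 2.1 shows that integration preserves self-concordance with no loss in the constant, and gives the exact range of constants for which this holds. The proof is a maximum principle along the heat flow in the nuisance variable. Heat flow arguments for second order properties go back to Brascamp and Lieb (1976); see Brigati and Pedrotti (2024) for recent results. The third order statement appears to be new.

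**No critical dimension for marginals.** Theorems 2.2 and 2.3 give explicit bounds in which neither $p$ nor any effective dimension of the model appears. The closest predecessor of Theorem 2.2 is the skewness bound of Bubeck and Eldan (2015) for log-concave laws, which is formally the case $n=0$.

**Ellipsoids and bands.** Theorems 2.4 and 2.5 treat credible sets of unrestricted dimension. The error depends only on $n$ and on the complexity of the set. Under local smoothness conditions, Gaussian approximation on ellipsoids persists up to the concentration threshold; see Section 2.5.

The approximating Gaussian law has the posterior mean and covariance. The joint mode cannot replace the mean, and we make no claim about frequentist coverage.

Section 2 states the general results and Section 3 applies them to three classes of models. The proofs are in the Appendix.

## 2 Dimension free bounds for self-concordant measures

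### 2.1 Setup and conditions

For a symmetric matrix $A$ write $A[u,v]=\langle Au,v\rangle$, and $\|u\|_A^2=A[u,u]$ if $A\ge0$. The letter $C$ denotes absolute constants. Let $V:\mathbb R^p\to\mathbb R\cup\{+\infty\}$ and let $n>0$ be a real number.

**$(\mathcal S_n)$** *The function $V$ is convex and lower semicontinuous, and its domain $\Omega$ is nonempty and open. On $\Omega$ it is $C^2$ with a locally Lipschitz Hessian. For almost every $x\in\Omega$ and all $u$,*
$$
\bigl|\nabla^3V(x)[u,u,u]\bigr|\le \frac{2}{\sqrt n}\,\bigl(\nabla^2V(x)[u,u]\bigr)^{3/2}. \tag{2.1}
$$

For a $C^3$ function this says that $V=nh$ with $h$ standard self-concordant. Let $\mathcal P_n$ be the class of probability measures, in any dimension, with a density proportional to $e^{-V}$ for such a $V$.

We use the following standard facts (Nesterov and Nemirovski, 1994, Chapter 2 and Appendix 1).

- Condition $(\mathcal S_n)$ is stable under sums and affine substitutions, provided the domain stays nonempty. Convex quadratics satisfy it for all $n$. In particular, a Gaussian prior does not change $n$.
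- A symmetric trilinear form has the same Euclidean operator norm as its restriction to the diagonal. So (2.1) extends to three different arguments.
- For a measure in $\mathcal P_n$ the Hessian is positive definite, and along each line $(V'')^{-1/2}$ is $n^{-1/2}$-Lipschitz. With $s=n^{-1/2}\|u\|_{\nabla^2V(x)}$, this gives
$$
n\{s-\log(1+s)\}\le V(x+u)-V(x)-\langle\nabla V(x),u\rangle\le n\{-s-\log(1-s)\}, \tag{2.2}
$$
where the upper bound holds for $s<1$.

Below, $X$ is a random vector in $\mathbb R^p$ with law in $\mathcal P_n$, mean $\bar x$ and covariance $\Sigma$. Also $\gamma_\Sigma\sim\mathcal N(0,\Sigma)$.

### 2.2 Marginalization

**Theorem 2.1.** *Let $n\ge1$. For every surjective linear map $Q:\mathbb R^p\to\mathbb R^q$, the law of $QX$ belongs to $\mathcal P_n$. In particular, $\mathcal P_n$ is closed under marginalization and convolution. For every $0<n<1$ the statement is false already for $p=2$, $q=1$.*

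The basic member of $\mathcal P_n$ is the Gamma law with shape $n+1$. Its potential $x-n\log x$ gives equality in (2.1), so the constant in the theorem cannot be improved.

**Remark 2.1.** At $n=1$, the difference of two independent Gamma variables has density $(1+|x|)e^{-|x|}/4$. Its potential satisfies $W''(x)=(1+|x|)^{-2}$, so (2.1) holds with equality for all $x\ne0$. This potential is not $C^3$, which explains the regularity chosen in $(\mathcal S_n)$.

Theorem 2.1 makes Laplace's method directly applicable to the marginal. Let $z^*$ minimize the potential $W$ of $QX$ and put $F=\nabla^2W(z^*)$. Then (2.2) gives, whatever $p$ is,
$$
\Bigl|W(z^*+u)-W(z^*)-\tfrac12\|u\|_F^2\Bigr|\le\frac{2\|u\|_F^3}{3\sqrt n},\qquad \|u\|_F\le\sqrt n/2 .
$$

### 2.3 Error bounds for Gaussian approximation

Throughout this section $n\ge1$.

#### 2.3.1 Linear functionals

Let $\Gamma_n$ be a Gamma variable with shape $n+1$, standardized to mean zero and variance one.

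**Theorem 2.2.** *Let $u\ne0$ and $\xi=\langle u,X-\bar x\rangle/\|u\|_\Sigma$. For every $\phi\in C^3(\mathbb R)$ of polynomial growth with $\phi'''\ge0$,*
$$
\mathbb E\phi(-\Gamma_n)\le\mathbb E\phi(\xi)\le\mathbb E\phi(\Gamma_n).
$$
*Consequently, for all $\mathtt x>0$,*
$$
|\mathbb E\xi^3|\le\frac2{\sqrt{n+1}},\qquad
\mathbb P\Bigl(\xi\ge\sqrt{2\mathtt x}+\frac{\mathtt x}{\sqrt{n+1}}\Bigr)\le e^{-\mathtt x}. \tag{2.3}
$$

#### 2.3.2 Total variation and Kullback–Leibler divergence

**Theorem 2.3.** *Let $Q:\mathbb R^p\to\mathbb R^q$ be surjective and $n>4q+4$. Then the Kullback–Leibler divergence satisfies*
$$
\mathcal K\bigl(\mathrm{law}(QX),\,\mathcal N(Q\bar x,Q\Sigma Q^\top)\bigr)\le\frac{2q^2}{n-4q-4}.
$$
*Hence*
$$
\sup_{A\ \mathrm{Borel}}\bigl|\mathbb P(Q(X-\bar x)\in A)-\mathbb P(Q\gamma_\Sigma\in A)\bigr|\le\frac{q}{\sqrt{n-4q-4}}.
$$

#### 2.3.3 Elliptic credible sets

For a nonzero linear map $Q$ of any rank, define
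$$
S=Q\Sigma Q^\top,\qquad \mathtt p_Q=\frac{(\operatorname{tr}S)^2}{\operatorname{tr}S^2},\qquad \delta=\sqrt{\mathtt p_Q/n}.
$$
The number $\mathtt p_Q\in[1,\operatorname{rank}Q]$ is the effective dimension of the credible set. It can stay bounded while the effective dimension of the model tends to infinity.

**Theorem 2.4.** *If $3\|S\|^2\le\operatorname{tr}S^2$, then*
$$
\sup_{z>0}\bigl|\mathbb P(\|Q(X-\bar x)\|\le z)-\mathbb P(\|Q\gamma_\Sigma\|\le z)\bigr|\le C\,\delta\log^2(e+1/\delta).
$$
*Without the condition on $S$, the left-hand side is at most $C\sqrt\delta\,\log(e+1/\delta)$.*

The condition on $S$ is the one used for elliptic sets in Spokoiny (2022).

#### 2.3.4 Simultaneous credible bands

**Theorem 2.5.** *For $m\ge2$, any vectors $v_1,\dots,v_m$ and any intervals $I_1,\dots,I_m$,*
$$
\bigl|\mathbb P(\langle v_j,X-\bar x\rangle\in I_j\ \forall j)-\mathbb P(\langle v_j,\gamma_\Sigma\rangle\in I_j\ \forall j)\bigr|\le C\Bigl(\frac{\log^5(mn)}{n}\Bigr)^{1/4}.
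$$

No condition is imposed on the correlations. The rate is the one obtained for sums of independent vectors by Chernozhukov, Chetverikov, Kato and Koike (2022).

### 2.4 Critical dimension

The dimension of the model does not enter any of these bounds. The remaining conditions concern only the credible set.

*Intervals.* No condition is needed. The Gamma law shows that the rate $n^{-1/2}$ is optimal.

*Ellipsoids.* The condition $\mathtt p_Q\ll n$ cannot be relaxed. Take $V(x)=-n\log(1-\|x\|^2)$ on the unit ball and $Q=I$, so that $\mathtt p_Q=p$. Then $\|X\|^2$ has the Beta law with parameters $(p/2,n+1)$. It has the same mean as $\|\gamma_\Sigma\|^2$, and the ratio of the variances is $(n+1)/(n+2+p/2)$. If $p/n\to\rho>0$, both variables are asymptotically normal and this ratio tends to $2/(2+\rho)<1$. So the distance in Theorem 2.4 does not tend to zero.

*Bands.* For independent Gamma coordinates, Cramér's moderate deviation theorem shows that the approximation fails when $\log^3m\asymp n$. We leave the gap between the exponents 3 and 5 open.

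*Mean and mode.* For $p$ independent Gamma coordinates, the mean of their sum is $\sqrt{p/(n+1)}$ standard deviations away from its value at the joint mode. So for $p\gtrsim n$ the usual Laplace approximation can misplace a marginal although that marginal is nearly Gaussian.

### 2.5 Local smoothness conditions

Below the concentration threshold, a local condition suffices. As in Spokoiny (2022), let
$$
V(x)=-\ell(x)+\tfrac12\|G(x-x_0)\|^2
$$
with $\ell$ concave and $C^3$. Let $x^*$ be the mode, and put
$$
D^2=-\nabla^2\ell(x^*)>0,\qquad D_G^2=D^2+G^2,\qquad \mathtt p_G=\operatorname{tr}(D^2D_G^{-2}),\qquad \mathtt r=3\sqrt{\mathtt p_G}+3+\sqrt{3\mathtt x}.
$$

**Proposition 2.6.** *There is an absolute constant $c_0>0$ with the following property. Suppose that $\mathsf c_3\mathtt r\le c_0\sqrt n$ and*
$$
|\nabla^3\ell(x^*+u)[v,v,v]|\le\mathsf c_3n^{-1/2}\|Dv\|^3\qquad\text{for all }v\text{ and }\|Du\|\le2\mathtt r .
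$$
*Then the posterior is within total variation distance $e^{-\mathtt x}$ of a measure $\tilde\mu\in\mathcal P_{n'}$, where $n'=c_0n/\mathsf c_3^2\ge1$. The covariance of $\tilde\mu$ lies between $\frac23D_G^{-2}$ and $2D_G^{-2}$.*

Thus Theorems 2.4 and 2.5 hold for the posterior with $n'$ in place of $n$, with the mean and covariance of $\tilde\mu$, and with an extra error $e^{-\mathtt x}$.

Take $Q=D$, $\mathsf c_3\asymp1$, and $\operatorname{tr}\{(DD_G^{-2}D)^2\}\asymp\mathtt p_G\gg1$. Spokoiny (2022) bounds the error on such balls by $\sqrt{\mathtt p_G^3/n}$. Here it is of order $\sqrt{\mathtt p_G/n}$ up to a logarithmic factor, and it vanishes throughout the range $\mathtt p_G\ll n$. The price is that the third derivative is controlled in all directions $v$, and that the covariance of $\tilde\mu$ replaces $D_G^{-2}$.

## 3 Gaussian approximation in models of unrestricted dimension

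In the following models $(\mathcal S_n)$ holds globally. Every theorem of Section 2.3 then applies with no condition on $p$, and the model may be misspecified.

**Gaussian graphical models.** Observe $Y_1,\dots,Y_N\in\mathbb R^d$, modelled as independent $\mathcal N(0,\Theta^{-1})$. The precision matrix $\Theta$ has the zero pattern of a given graph. The $G$-Wishart prior has density proportional to $(\det\Theta)^{(b-2)/2}e^{-\operatorname{tr}(D_0\Theta)/2}$, with $b>2$ and $D_0>0$. The posterior potential is
$$
V(\Theta)=-\frac{N+b-2}{2}\log\det\Theta+\frac12\operatorname{tr}\Bigl\{\Bigl(D_0+\sum_iY_iY_i^\top\Bigr)\Theta\Bigr\}.
$$
Since $-\log\det$ is standard self-concordant, $(\mathcal S_n)$ holds with $n=N/2$. Theorems 2.3 and 2.5 give the following.

**Corollary 3.1.** *Let $N>16$. For every $d$, every graph, decomposable or not, and all data, the posterior law of each linear functional of $\Theta$ is within total variation distance $\sqrt{2/(N-16)}$ of the Gaussian law with the same mean and variance. For simultaneous bands on all entries of $\Theta$, the error of Gaussian approximation is at most $C\{\log^5(dN)/N\}^{1/4}$.*

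**Log-concave exponential families.** Let $n$ observations be modelled by the density $e^{\langle x,y\rangle-\psi(x)}\rho(y)$ with $\rho$ log-concave. By Bubeck and Eldan (2015, Lemma 2), every centered log-concave variable satisfies $|\mathbb E\xi^3|\le2(\mathbb E\xi^2)^{3/2}$. So $\psi$ satisfies $(\mathcal S_1)$. Under a flat, Gaussian or conjugate prior, the posterior belongs to $\mathcal P_n$ whenever it is proper.

**Poisson inverse problems.** Let $Y_i$ be modelled as independent Poisson variables with means $\langle A_i,x\rangle$, as in emission tomography. Use a Gaussian prior restricted to the cone where all these means are positive. Then
$$
V(x)=\sum_i\bigl\{\langle A_i,x\rangle-Y_i\log\langle A_i,x\rangle\bigr\}+\tfrac12\|G(x-x_0)\|^2 .
$$
If all counts are positive, $(\mathcal S_n)$ holds with $n=\min_iY_i$. The number of pixels, the number of detectors and the conditioning of the operator play no role.

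The parameter $n$ measures self-concordance and need not be of the order of the sample size. For example, in the regime of Sáenz and Sur (2026) a non-Gaussian prior remains visible in the marginals, and $(\mathcal S_n)$ does not hold with large $n$.

## Appendix A. Tools and proofs

Put $\tau=2/\sqrt n$. Below, $\gamma$ is a standard Gaussian vector and $\|\cdot\|_{L^r}$ is the norm of a random variable.

### A.1 Regular potentials

Call $V$ *regular* if it is $C^\infty$ on $\mathbb R^p$, $\nabla^2V\ge\varepsilon I$ for some $\varepsilon>0$, and each derivative of order at least two is bounded.

**Lemma A.1.**

(i) *Let $V$ satisfy $(\mathcal S_n)$ with $e^{-V}$ integrable. There are regular $V_k$ satisfying $(\mathcal S_n)$ such that $V_k\to V$ pointwise and $V_k(x)\ge\alpha\|x\|-\beta$, with $\alpha>0$ and $\beta$ independent of $k$.*

(ii) *If $V$ is regular, so is its marginal (1.1). The bounds depend only on those of $V$ and on the dimension.*

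(iii) *Let regular $W_k$ satisfy $(\mathcal S_n)$ and converge pointwise to $W>-\infty$, with $0<\int e^{-W}<\infty$. Then the lower semicontinuous hull of $W$ satisfies $(\mathcal S_n)$.*

*Proof.* (i) Consider the Moreau envelope $U(x)=\min_y\{V(y)+k\|x-y\|^2/2\}$. The minimizer $y\in\Omega$ solves $x=y+\nabla V(y)/k$, and $\nabla U(x)=\nabla V(y)$. Put $H=\nabla^2V(y)$ and $v=(I+H/k)^{-1}u$. Differentiation gives $\nabla^2U=H(I+H/k)^{-1}\le kI$ and, almost everywhere,
$$
\nabla^2U(x)[u,u]=H[v,v]+\|Hv\|^2/k,\qquad \nabla^3U(x)[u,u,u]=\nabla^3V(y)[v,v,v].
$$
So $U+\|x\|^2/(2k)$ satisfies $(\mathcal S_n)$. Its Hessian is bounded above and below, and hence is globally Lipschitz by (2.1).

Convolve this function with a smooth symmetric kernel of small support. The result is regular. As the support shrinks, the function changes uniformly by $o(1)$ and the constant in (2.1) changes by a factor $1+o(1)$. Multiplying by a factor in $[1,1+1/k]$ restores the constant. This defines $V_k$.

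Moreau envelopes converge pointwise to $V$. Integrability and convexity give $V\ge\alpha\|x\|-\beta$, and all the steps preserve this bound up to a fixed change of $\beta$.

(ii) A derivative of $W$ of order at least two is a finite sum of joint cumulants of $x$-derivatives of $V$, taken under the conditional law of $y$. A cumulant with one argument is the mean of a bounded function. A cumulant with several arguments is a polynomial in centered moments of Lipschitz functions of $y$. These moments are bounded because the conditional law is $\varepsilon$-strongly log-concave. Prékopa's theorem applied to $V-\varepsilon\|x\|^2/2$ gives $\nabla^2W\ge\varepsilon I$.

(iii) On the interior $\Omega$ of $\{W<\infty\}$, convexity gives locally uniform convergence and locally bounded gradients. The lower bound in (2.2) shows that $\nabla^2W_k$ is locally bounded, uniformly in $k$. By (2.1), so is $\nabla^3W_k$. Hence $W_k\to W$ in $C^2_{\rm loc}(\Omega)$, the third derivatives converge weakly, and (2.1) passes to the limit.

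The upper bound in (2.2) also passes to the limit. It shows that $x+u\in\Omega$ whenever $\|u\|_{\nabla^2W(x)}<\sqrt n$. Take $z\in\partial\Omega$ and $x\in\Omega$, and put $w(t)=W(z+t(x-z))$. Then $t^2w''(t)\ge n$, so $w(t)\to\infty$ as $t\downarrow0$. This limit is the value of the lower semicontinuous hull at $z$. ∎

By dominated convergence, the densities in (i) converge in $L^1$ together with all moments. After an affine correction tending to the identity, they have exactly the mean and covariance of the limit. Since $\mathcal K$ is lower semicontinuous, **it suffices to prove the inequalities of Theorems 2.2–2.5 for regular potentials**.

### A.2 Proof of Theorem 2.1

After a linear change of variables, $Q$ is the projection $w=(x,y)\mapsto x$. The marginals of the $V_k$ from Lemma A.1(i) converge pointwise to the marginal of $V$. By Lemma A.1(ii) and (iii), we may therefore assume that $V$ is regular.

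**Step 1. Heat flow in the nuisance variable.** Define
$$
V_t(x,y)=-\log\mathbb E\exp\{-V(x,y+\sqrt t\,\gamma)\}.
$$
For $t>0$,
$$
\partial_tV_t=\tfrac12\Delta_yV_t-\tfrac12\|\nabla_yV_t\|^2. \tag{A.1}
$$
Fix $t_0>0$. Up to a constant, $V_t$ is a marginal of $V(x,y+\sqrt t z)+\|z\|^2/2$. By Lemma A.1(ii), it is regular uniformly in $t\in[0,t_0]$. Its spatial derivatives are jointly continuous up to $t=0$, and its gradient grows at most linearly.

For a fixed direction $u\in\mathbb R^p\setminus\{0\}$, put
$$
H=\partial_u^2V_t,\qquad T=\partial_u^3V_t,\qquad R=\frac{T}{H^{3/2}},\qquad a=\nabla_y\partial_uV_t,\qquad b=\nabla_y\partial_u^2V_t .
$$
The function $R(t,w,u)$ is bounded for $t\le t_0$, odd in $u$, and homogeneous of degree zero in $u$. We have $R\le\tau$ at $t=0$, and we show that this persists.

**Step 2. The equation for $R$.** Let $\mathcal D=\partial_t-\frac12\Delta_y+\langle\nabla_yV_t,\nabla_y\rangle$. Differentiating (A.1) twice and three times in the direction $u$ gives
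$$
\mathcal DH=-\|a\|^2,\qquad \mathcal DT=-3\langle a,b\rangle .
$$
Since $\nabla_yH=b$, the product and chain rules applied to $T=RH^{3/2}$ give
$$
\mathcal DT=H^{3/2}\mathcal DR-R\Bigl(\tfrac32H^{1/2}\|a\|^2+\tfrac38H^{-1/2}\|b\|^2\Bigr)-\tfrac32H^{1/2}\langle b,\nabla_yR\rangle .
$$
With $\mathcal L=\mathcal D-\frac{3}{2H}\langle b,\nabla_y\rangle$, this becomes
$$
\mathcal LR=-\frac{3\langle a,b\rangle}{H^{3/2}}+\frac{3R\|a\|^2}{2H}+\frac{3R\|b\|^2}{8H^2}. \tag{A.2}
$$

Suppose that $u$ maximizes $R(t,w,\cdot)$. Setting the gradient in $u$ to zero gives
$$
\nabla^3V_t[u,u,\cdot\,]=\frac TH\,\nabla^2V_t[u,\cdot\,].
$$
The $y$-components of this identity read $b=RH^{1/2}a$. At such a direction, (A.2) reduces to
$$
\mathcal LR=\frac38\,R\,(R^2-4)\,\frac{\|a\|^2}{H}. \tag{A.3}
$$
The assumption $n\ge1$ means $\tau\le2$, which is exactly the range where the right-hand side is nonpositive at $R=\tau$.

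**Step 3. Maximum principle.** Restrict $u$ to the unit sphere and $t$ to $[0,t_0]$. By uniform regularity there is a finite $K>0$ such that:

- $|\mathcal L(1+\|w\|^2)|\le K(1+\|w\|^2)$;
- $\mathcal LR\le K(R-\tau)$ whenever $u$ is a maximizing direction and $R>\tau$.

The second bound follows from (A.3) and $R^2-4\le(R-\tau)(R+\tau)$. For $\eta>0$ consider
$$
\Phi(t,w,u)=e^{-2Kt}(R-\tau)-\eta(1+\|w\|^2).
$$
Suppose that $\sup\Phi>0$. As $R$ is bounded, the supremum is attained. At the maximum point $t>0$, $R>\tau$, and $u$ is a maximizing direction. There $\partial_t\Phi\ge0$, $\nabla_y\Phi=0$ and $\Delta_y\Phi\le0$, so $\mathcal L\Phi\ge0$. On the other hand,
$$
\mathcal L\Phi\le-Ke^{-2Kt}(R-\tau)+\eta K(1+\|w\|^2)=-K\Phi<0 .
$$
This is a contradiction. Letting $\eta\to0$ gives $R\le\tau$, and so $|R|\le\tau$. Thus $V_t$ satisfies $(\mathcal S_n)$ for every $t$.

**Step 4. The limit $t\to\infty$.** We have
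$$
V_t(x,0)-\frac{p-q}2\log(2\pi t)=-\log\int e^{-V(x,y)-\|y\|^2/(2t)}\,dy .
$$
As functions of $x$, these are regular and satisfy $(\mathcal S_n)$. They converge pointwise to $W$, and Lemma A.1(iii) proves the first claim. A convolution is a linear image of a product measure, so it is covered too.

**Step 5. Failure for $n<1$.** A pair of independent Gamma variables with shape $n+1$ has its law in $\mathcal P_n$. Their difference has a positive density $\rho$ with Fourier transform $(1+t^2)^{-n-1}$. For $0<h<1$,
$$
\rho(2h)-4\rho(h)+6\rho(0)-4\rho(-h)+\rho(-2h)=\frac8\pi\int\frac{\sin^4(th/2)}{(1+t^2)^{n+1}}\,dt\ge C^{-1}h^{2n+1},
$$
as one sees by integrating over $[1/h,2/h]$. If $\rho''$ were Lipschitz near zero, the left-hand side would be $O(h^3)$. For $n<1$ this is impossible, so the law of the difference belongs to no class $\mathcal P_{n'}$. ∎

### A.3 Proof of Theorem 2.2

We use the sign change method of Karlin and Novikoff (1963). By Theorem 2.1 and Lemma A.1(ii), $\xi$ has a density $f=e^{-W}$ with $W$ regular and satisfying $(\mathcal S_n)$. Let $g$ be the density of $\Gamma_n$, with support $(x_0,\infty)$. On this interval, $\Psi=\log(g/f)$ satisfies
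$$
\Psi''(x)=W''(x)-\frac n{(x-x_0)^2}.
$$
So $\Psi''$ has the sign of $(x-x_0)/\sqrt n-W''(x)^{-1/2}$. This function is nondecreasing, since $(W'')^{-1/2}$ is $n^{-1/2}$-Lipschitz. Hence $\Psi$ is first concave and then convex.

Also $\Psi(x_0+)=-\infty$ and $\Psi(+\infty)=+\infty$, and $g<f$ to the left of $x_0$. Therefore there are $x_1\le x_2\le x_3$ such that
$$
\{g(x)-f(x)\}(x-x_1)(x-x_2)(x-x_3)\ge0\qquad\text{for all }x .
$$
Let $P$ be the polynomial of degree at most two which interpolates $\phi$ at these nodes, counted with multiplicity. Then $\phi(x)-P(x)=\frac16\phi'''(\zeta_x)\prod_i(x-x_i)$ for some $\zeta_x$. Both laws have mean zero and variance one, so
$$
\int\phi\,(g-f)=\int(\phi-P)(g-f)\ge0 .
$$
The lower bound follows by applying this to $-\xi$ and $-\phi(-x)$.

The choice $\phi(x)=x^3$ gives the first part of (2.3). For $0<\lambda<\sqrt{n+1}$, approximate $e^{\lambda x}$ from below by truncating its third derivative on a right half-line. This gives
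$$
\log\mathbb Ee^{\lambda\xi}\le\log\mathbb Ee^{\lambda\Gamma_n}\le\frac{\lambda^2}{2(1-\lambda/\sqrt{n+1})},
$$
and Chernoff's bound gives the second part. ∎

### A.4 Proof of Theorem 2.3

The use of the logarithmic Sobolev inequality for Laplace approximation follows Kasprzak, Giordano and Broderick (2025). By Theorem 2.1, $Y=QX$ has a regular potential $W$ satisfying $(\mathcal S_n)$. Put $H=\nabla^2W(Y)$. After a linear change of variables, $\mathbb EH=I_q$. Let $k=\mathbb E\operatorname{tr}H^{-1}$.

The inequality of Brascamp and Lieb (1976) states that
$$
\operatorname{Var}\phi(Y)\le\mathbb E\|\nabla\phi(Y)\|_{H^{-1}}^2 .
$$
In particular, $\operatorname{tr}\operatorname{Cov}Y\le k$. Let $A$ denote either $H$ or $H^{-1}$. We have $\partial_vH^{-1}=-H^{-1}(\partial_vH)H^{-1}$, so in both cases (2.1) gives
$$
\|\nabla A_{ij}\|_{H^{-1}}^2\le\tau^2A_{ii}A_{jj},\qquad \|\nabla\operatorname{tr}A\|_{H^{-1}}\le\tau\operatorname{tr}A .
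$$
Applying the Brascamp–Lieb inequality to $A_{ij}$ and then to $\operatorname{tr}A$ yields
$$
\sum_{i,j}\operatorname{Var}A_{ij}\le\tau^2\,\mathbb E(\operatorname{tr}A)^2\le\frac{\tau^2}{1-\tau^2}(\mathbb E\operatorname{tr}A)^2=\frac4{n-4}(\mathbb E\operatorname{tr}A)^2 .
$$
Since $\operatorname{tr}(HH^{-1})=q$, the Cauchy–Schwarz inequality gives
$$
k-q=-\sum_{i,j}\operatorname{Cov}\bigl(H_{ij},(H^{-1})_{ij}\bigr)\le\frac{4qk}{n-4}.
$$
Hence $k-q\le4q^2/(n-4q-4)$.

Integration by parts gives $\mathbb E\|\nabla W(Y)\|^2=q$ and $\mathbb E\langle\nabla W(Y),Y-\mathbb EY\rangle=q$. By the Gaussian logarithmic Sobolev inequality,
$$
\mathcal K\bigl(\mathrm{law}(Y),\mathcal N(\mathbb EY,I_q)\bigr)\le\tfrac12\mathbb E\|\nabla W(Y)-(Y-\mathbb EY)\|^2=\tfrac12(\operatorname{tr}\operatorname{Cov}Y-q)\le\tfrac12(k-q).
$$
Among Gaussian laws, the one with matching mean and covariance minimizes this divergence. Pinsker's inequality gives the second claim. ∎

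### A.5 A martingale with nearly constant covariance

Let the law $\mu$ of $X$ have a regular potential. By affine invariance, assume $\bar x=0$ and $\Sigma=I$. We use the stochastic localization of Eldan (2013). It was applied to Gaussian approximation of sums by Eldan, Mikulincer and Zhai (2020) and by Fang and Koike (2022). The new input here is the bound (2.3) on third cumulants.

Let $\mu_t(dx)\propto\exp\{\langle\theta_t,x\rangle-K_t[x,x]/2\}\mu(dx)$, with mean $a_t$, covariance $A_t$ and third cumulant tensor $\kappa_t$. For a standard Brownian motion $B_t$, the parameters solve
$$
d\theta_t=A_t^{-1}a_t\,dt+A_t^{-1/2}dB_t,\qquad dK_t=A_t^{-1}dt,\qquad \theta_0=0,\quad K_0=0 .
$$
The coefficients are smooth, so a local solution exists. By Itô's formula, $\int\phi\,d\mu_t$ is a martingale for bounded $\phi$, and $M_t=e^tA_t$ satisfies
$$
da_t=e^{-t/2}M_t^{1/2}dB_t,\qquad dM_t=e^t\kappa_t[\,\cdot\,,\cdot\,,A_t^{-1/2}dB_t].
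$$
Since $K_t\ge0$, the measure $\mu_t$ belongs to $\mathcal P_n$. By (2.3) and polarization,
$$
|\kappa_t[u,v,w]|\le\tau\|u\|_{A_t}\|v\|_{A_t}\|w\|_{A_t}. \tag{A.4}
$$
It follows that $\log\det A_t$ has bounded drift and diffusion coefficients. Also $A_t\le\varepsilon^{-1}I$ by strong log-concavity. So $A_t^{-1}$, $a_t$, $K_t$ and $\theta_t$ stay bounded on bounded time intervals, and the solution is global.

By (A.4), $M_t$ is a martingale, so $\mathbb E\operatorname{tr}A_t=pe^{-t}\to0$. Hence the martingale $a_t$ converges in $L^2$ to a limit $a_\infty$ with law $\mu$.

Put $N_t=M_t-I$ and $Y_t=a_t+e^{-t/2}\gamma$, with $\gamma$ independent of $B$. Thus $Y_0=\gamma$ and $Y_\infty\sim\mu$.

**Lemma A.2.** *Let $\mathcal N$ be a finite set of unit vectors and $\max(2,\log|\mathcal N|)\le s\le n/32$. Then*
$$
\Bigl\|\max_{u\in\mathcal N}|N_t[u,u]|\Bigr\|_{L^s}\le C\sqrt{s/n}\;e^{t/8}.
$$

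*Proof.* By (A.4), $\rho_t=M_t[u,u]$ solves $d\rho_t=\rho_t\langle\sigma_t,dB_t\rangle$ with $\rho_0=1$ and $\|\sigma_t\|\le\tau$. Hence $\|\rho_t\|_{L^s}\le e^{s\tau^2t/2}\le e^{t/16}$. The Burkholder–Davis–Gundy inequality for continuous martingales, whose constant is of order $\sqrt s$, gives
$$
\|\rho_t-1\|_{L^s}\le C\tau\sqrt{st}\,e^{t/16}.
$$
Taking the maximum costs a factor $|\mathcal N|^{1/s}\le e$. ∎

The next lemma turns such bounds into bounds on distribution functions.

**Lemma A.3.** *Let $h$ be continuous, $\epsilon>0$, $r\ge2$, and $\omega=\sup_z\mathbb P(z<h(\gamma)\le z+\epsilon)$. Suppose that for each $z$ there is a $C^2$ function $\phi_z$, with bounded first and second derivatives, such that $\mathbb 1\{h\le z\}\le\phi_z\le\mathbb 1\{h\le z+\epsilon\}$ and, for all $t\ge0$,*
$$
\bigl|\mathbb E\langle N_t,\nabla^2\phi_z(Y_t)\rangle\bigr|\le\tfrac1{15}\,e^{5t/8}\,\mathbb P\bigl(z<h(Y_t)\le z+\epsilon\bigr)^{1-1/r}. \tag{A.5}
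$$
*Then $\sup_z|\mathbb P(h(X)\le z)-\mathbb P(h(\gamma)\le z)|\le3\omega+e^{-r}$.*

*Proof.* Apply Itô's formula to $(t,a)\mapsto\mathbb E\phi_z(a+e^{-t/2}\gamma)$ along $a_t$. For $t\in[0,\infty]$ this gives
$$
\mathbb E\phi_z(Y_t)-\mathbb E\phi_z(\gamma)=\frac12\int_0^te^{-s}\,\mathbb E\langle N_s,\nabla^2\phi_z(Y_s)\rangle\,ds .
$$
Let $\Delta$ be the supremum of $|\mathbb P(h(Y_t)\le z)-\mathbb P(h(\gamma)\le z)|$ over $z$ and $t\in[0,\infty]$. The probability in (A.5) is at most $\omega+2\Delta$. Using $\phi_z$ and $\phi_{z-\epsilon}$, and the inequality $x^{1-1/r}\le e(x+e^{-r})$, we get
$$
\Delta\le\omega+\tfrac4{45}(\omega+2\Delta)^{1-1/r}\le\omega+\tfrac14(\omega+2\Delta+e^{-r}).
$$
Rearranging proves the lemma. ∎

### A.6 Proof of Theorem 2.5

We may assume that $\log^5(mn)/n$ is smaller than a suitable absolute constant. Up to a null set, the event has the form $\{h\le0\}$, where $h(x)=\max_j(\langle v_j,x\rangle-z_j)$ involves at most $2m$ unit vectors $v_j$.

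We use the smooth maximum as in Chernozhukov, Chetverikov and Kato (2017). With $\beta=2\log(2m)/\epsilon$, put
$$
F(x)=\beta^{-1}\log\sum_j e^{\beta(\langle v_j,x\rangle-z_j)},\qquad\text{so that}\quad h\le F\le h+\epsilon/2 .
$$
Let $\phi_z=g\circ F$, where $g$ decreases smoothly from 1 to 0 on $[z+\epsilon/2,z+\epsilon]$, with $|g'|\le C/\epsilon$ and $|g''|\le C/\epsilon^2$. Then $\nabla^2\phi_z=\sum_{i,j}c_{ij}v_iv_j^\top$ with
$$
\sum_{i,j}|c_{ij}|\le C\epsilon^{-2}\log m\;\mathbb 1\{z<h\le z+\epsilon\}.
$$
Take $r=\log n$. Apply Lemma A.2 to the normalized nonzero vectors $v_i\pm v_j$, with $s=C\log(mn)$. By polarization,
$$
\Bigl\|\max_{i,j}|N_t[v_i,v_j]|\Bigr\|_{L^r}\le C\sqrt{\log(mn)/n}\;e^{t/8}.
$$
By Hölder's inequality, (A.5) holds if $\epsilon^2=C\log m\,\sqrt{\log(mn)/n}$ with $C$ large enough.

Nazarov's inequality gives $\omega\le C\epsilon\sqrt{\log m}$ for arbitrary correlations (Chernozhukov, Chetverikov and Kato, 2017, Lemma A.1). Lemma A.3 now proves the theorem. ∎

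### A.7 Proof of Theorem 2.4

After whitening, rotating and rescaling, we have to compare the laws of $F(X)$ and $F(\gamma)$, where
$$
F(x)=\sum_j\lambda_jx_j^2,\qquad \lambda_1\ge\lambda_2\ge\dots\ge0,\qquad\sum_j\lambda_j^2=1,\qquad\sum_j\lambda_j=\sqrt{\mathtt p_Q}.
$$
We may assume that $\delta$ is smaller than a suitable absolute constant. Then $n\ge\delta^{-2}$ is large. Put
$$
r=2+\log(1/\delta),\qquad k=\lfloor n/100\rfloor .
$$

For a set $J$ of at most $k$ coordinates, let $\Pi_J$ be the coordinate projection. Its range has a $1/4$-net of the unit sphere with at most $9^{|J|}$ points. So Lemma A.2 gives
$$
\bigl\|\,\|\Pi_JN_t\Pi_J\|\,\bigr\|_{L^{2r}}\le C\sqrt{(|J|+r)/n}\;e^{t/8}. \tag{A.6}
$$
Jensen's inequality and Borell's lemma for log-concave measures give
$$
\bigl\|\,\|\Pi_Ja_t\|\,\bigr\|_{L^s}\le\bigl\|\,\|\Pi_JX\|\,\bigr\|_{L^s}\le Cs\sqrt{|J|},\qquad s\ge1. \tag{A.7}
$$
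Write $F=h+R+\sum_{j>k}\lambda_j$, where
$$
h(x)=\sum_{j\le k}\lambda_jx_j^2,\qquad R(x)=\sum_{j>k}\lambda_j(x_j^2-1).
$$

**Step 1. The remainder $R$.** Split the indices $j>k$ into consecutive blocks of size $k$; the last block may be shorter. For one block $J$, let $\Lambda_J$ be the diagonal matrix with entries $\lambda_j\mathbb 1\{j\in J\}$. Itô's formula gives
$$
\Lambda_J[a_\infty,a_\infty]-\operatorname{tr}\Lambda_J=2\int_0^\infty\langle\Lambda_Ja_t,da_t\rangle+\int_0^\infty e^{-t}\langle\Lambda_J,N_t\rangle\,dt .
$$
By (A.6) and (A.7), the second moment of the stochastic integral is at most
$$
\|\Lambda_J\|^2\int_0^\infty e^{-t}\,\mathbb E\bigl\{(1+\|\Pi_JN_t\Pi_J\|)\,\|\Pi_Ja_t\|^2\bigr\}dt\le Ck\|\Lambda_J\|^2 .
$$
By Lemma A.2 for single coordinates, the last integral in Itô's formula has $L^1$ norm at most $Ckn^{-1/2}\|\Lambda_J\|\le C\sqrt k\,\|\Lambda_J\|$.

Monotonicity of the $\lambda_j$ gives $\sum_J\|\Lambda_J\|\le k^{-1}\sum_j\lambda_j$. Therefore
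$$
\mathbb E|R(X)|\le C\sqrt{\mathtt p_Q/k}\le C\delta .
$$
A quadratic polynomial $P$ of a log-concave vector satisfies $\|P\|_{L^r}\le Cr^2\|P\|_{L^1}$ (Carbery and Wright, 2001). Put $\epsilon=C_1r^2\delta$, with $C_1$ a large absolute constant. Markov's inequality gives
$$
\mathbb P(|R(X)|>\epsilon)\le\delta,\qquad \mathbb P(|R(\gamma)|>\epsilon)\le\delta. \tag{A.8}
$$
The second bound is a special case of the first, since the Gaussian law belongs to $\mathcal P_n$.

**Step 2. The main part $h$.** We check (A.5) for $\phi_z=g\circ h$, where $g$ decreases smoothly from 1 to 0 on $[z,z+\epsilon]$ and $|g'|\le2/\epsilon$. Let $\Lambda$ be the diagonal matrix of $h$. Let $\Pi_l$ project on the coordinates $j\le k$ with $2^l\le j<2^{l+1}$. Define the block triangular matrix
$$
L=\sum_l\Pi_lN_t\Bigl(\Pi_l+2\sum_{l'<l}\Pi_{l'}\Bigr).
$$
Its symmetric part is the restriction of $N_t$ to the first $k$ coordinates. Gaussian integration by parts in $\gamma$ gives
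$$
\mathbb E\langle N_t,\nabla^2\phi_z(Y_t)\rangle=2e^{t/2}\,\mathbb E\bigl\{g'(h(Y_t))\,\Xi\bigr\},\qquad
\Xi=\langle L^\top\Lambda a_t,\gamma\rangle+e^{-t/2}\langle\gamma,\Lambda L\gamma\rangle .
$$
Conditionally on the Brownian motion, the $L^r$ norm of $\Xi$ is at most
$$
C\sqrt r\,\|L^\top\Lambda a_t\|+|\operatorname{tr}(\Lambda L)|+Cr\|\Lambda L\|_{\rm Fr}.
$$
The block row $\Pi_lL$ involves only the first $\min(k,2^{l+1})$ coordinates. So (A.6) shows that $\zeta_l=\|\Pi_lL\|$ satisfies
$$
\|\zeta_l\|_{L^{2r}}\le C\sqrt{2^lr/n}\;e^{t/8}.
$$
Moreover,
$$
\|L^\top\Lambda a_t\|\le\sum_l\lambda_{2^l}\zeta_l\|\Pi_la_t\|,\qquad
\|\Lambda L\|_{\rm Fr}\le\sum_l\lambda_{2^l}2^{l/2}\zeta_l,\qquad
\operatorname{tr}(\Lambda L)=\sum_{j\le k}\lambda_j(N_t)_{jj}.
$$
Combine these with (A.7), Lemma A.2 and $\sum_l2^l\lambda_{2^l}\le2\sum_j\lambda_j$. The result is
$$
\|\Xi\|_{L^r}\le Cr^2n^{-1/2}e^{t/8}\sum_j\lambda_j=Cr^2\delta\,e^{t/8}.
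$$
By Hölder's inequality, (A.5) holds once $C_1$ is large enough.

**Step 3. Conclusion.** Let $\omega_F(\epsilon)=\sup_z\mathbb P(z\le F(\gamma)\le z+\epsilon)$. By (A.8), the quantity $\omega$ in Lemma A.3 is at most $\omega_F(3\epsilon)+\delta$. Lemma A.3 and (A.8) then give
$$
\sup_z|\mathbb P(F(X)\le z)-\mathbb P(F(\gamma)\le z)|\le C\{\omega_F(3\epsilon)+\delta\}.
$$
The characteristic function $\varphi$ of $F(\gamma)$ satisfies
$$
|\varphi(t)|=\prod_j(1+4t^2\lambda_j^2)^{-1/4}\le(1+4t^2)^{-1/4}.
$$
Esseen's inequality $\omega_F(\epsilon)\le C\epsilon\int_0^{1/\epsilon}|\varphi|$ therefore gives $\omega_F(\epsilon)\le C\sqrt\epsilon$.

If $\lambda_1^2\le1/3$, concavity of the logarithm gives $|\varphi(t)|\le(1+4t^2/3)^{-3/4}$. This is integrable, so $\omega_F(\epsilon)\le C\epsilon$. Substituting $\epsilon=C_1r^2\delta$ proves both claims. ∎

### A.8 Proof of Proposition 2.6

Put $\tau_3=\mathsf c_3n^{-1/2}$ and $\delta_3(u)=V(x^*+u)-V(x^*)-\|D_Gu\|^2/2$. Fix a smooth $\chi$ with values in $[0,1]$, equal to 1 on $(-\infty,1]$ and to 0 on $[3,\infty)$. Let $\tilde\mu$ have the potential
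$$
\tilde V(x^*+u)=\tfrac12\|D_Gu\|^2+\chi(\|Du\|^2/\mathtt r^2)\,\delta_3(u).
$$
Measure derivatives in the norm $\|D\cdot\|$. For $0\le j\le3$ and $\|Du\|\le2\mathtt r$, the $j$-th derivative of $\delta_3$ is at most $C\tau_3\mathtt r^{3-j}$, and that of the cutoff is at most $C\mathtt r^{-j}$. For small $c_0$, Leibniz's rule gives, everywhere,
$$
D_G^2-\tfrac12D^2\le\nabla^2\tilde V\le D_G^2+\tfrac12D^2,\qquad|\nabla^3\tilde V[v,v,v]|\le C\tau_3\|Dv\|^3 .
$$
Hence $\tilde\mu\in\mathcal P_{n'}$, and $n'\ge\mathtt r^2/c_0\ge1$. The covariance bounds follow from the Brascamp–Lieb and Cramér–Rao inequalities.

We now use the concentration theorem of Katsevich and Spokoiny (2025, Section 2.2). It concerns a potential with minimizer $x^*$ and Hessian $D_G^2$ there, and a matrix $\mathbb D>0$ with $\|\mathbb DD_G^{-1}\|=1$. Suppose that the Hessian is everywhere at least $D_G^2-\mathbb D^2$, and that the remainder of the quadratic expansion is at most $\|\mathbb Du\|^2/6$ in absolute value for $\|\mathbb Du\|\le\rho$. Put $\mathtt p=\operatorname{tr}(\mathbb D^2D_G^{-2})$. Then for $\rho\ge3+3\sqrt{\mathtt p}$,
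$$
\mathbb P\bigl(\|\mathbb D(X-x^*)\|>\rho\bigr)\le\tfrac13\exp\{-(\rho-3\sqrt{\mathtt p})^2/3\}.
$$
Apply this to both $V$ and $\tilde V$, with $\alpha=\|DD_G^{-1}\|\le1$, $\mathbb D=D/\alpha$ and $\rho=\mathtt r/\alpha$. Each measure gives mass at most $e^{-\mathtt x}/3$ to the complement of $\{\|D(x-x^*)\|\le\mathtt r\}$. On this set their densities are proportional, which proves the total variation bound. ∎
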